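\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,bm,dsfont,a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bX}{{\bm X}}
\newcommand{\bY}{{\bm Y}}
\newcommand{\bV}{{\bm V}}
\newcommand{\bP}{{\bm P}}
\newcommand{\bF}{{\bm F}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\sC}{\mathsf C}
\newcommand{\su}{\mathsf u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\uw}{\underline w}
\newcommand{\1}{\mathds 1}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\d}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\newtheorem{condition}{Condition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
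\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Tracer particles beyond the Ehrenfest time]{Tracer particles in an interacting boson gas beyond the Ehrenfest time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $m$ tracer particles of mass $N$ in a mean-field gas of about $N$ interacting bosons in $\R^3$. The known derivations of the Newton--Hartree equations for this system stop at times of order $\log N$, when instabilities can amplify quantum fluctuations to macroscopic size. We prove that the equations predict the statistics of the tracers, and all reduced density matrices of the gas, up to times $N^\gamma$ with $\gamma>0$, provided that the initial condensate has a Gaussian random component. This component may vanish as $N\to\infty$. The system is closed, and nothing is assumed about the stability or dispersion of solutions. The result includes the Hartree equation without tracers. The proof shows that the quantum fluctuations can be hidden in the randomness of the fast bosons.
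\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study $m\ge0$ heavy particles, called tracers, which move through a weakly interacting boson gas. The mass of a tracer and the expected number of bosons are both of order $N$. The state space is
\[
\mathscr H=L^2(\R^{3m},\d\bX)\otimes\mathcal F_b ,\qquad \bX=(X^{(1)},\dots,X^{(m)}),
\]
where $\mathcal F_b$ is the bosonic Fock space over $L^2(\R^3)$. We write $\Omega$ for the vacuum, $a_x^*,a_x$ for the creation and annihilation operators, $N_b$ for the number operator, and $\bP=-i\nabla_\bX$.

C\'ardenas \cite{Ca} proved that localized tracers and a coherent state of the gas follow a coupled Newton--Hartree system, with an error at most $Ce^{Ct}N^{-1/4}$. Such a bound is empty after the \emph{Ehrenfest time} $t\sim\log N$. This is not a defect of the method: a wave packet of width $N^{-1/2}$ placed at a hyperbolic equilibrium has macroscopic width after that time. Nevertheless, classical field equations with random data are used over much longer times to predict the statistics of unstable and turbulent condensates \cite{SLC,Bl}. The persistence of classical behaviour in chaotic systems is usually explained by decoherence \cite{ZP}. Our aim is to derive it from the many-body Schr\"odinger equation, with the gas serving as its own environment.

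\subsection{The Hamiltonian}
The microscopic dynamics $i\partial_t\Psi_{N,t}=\mathcal H_N(t)\Psi_{N,t}$ is generated by
\begin{equation}\label{H}
\mathcal H_N(t)=-\frac{\Delta_\bX}{2N}+NU(t,\bX)+\d\Gamma\big(-\Delta+\uw(t,\cdot,\bX)\big)+\frac1{2N}\iint v(x-y)\,a_x^*a_y^*a_ya_x\,\d x\,\d y ,
\end{equation}
where
\[
\uw(t,x,\bX)=w_0(t,x)+\sum_{\ell=1}^m w_\ell(x-X^{(\ell)}).
\]
The potential $U$ contains the external and mutual forces on the tracers, and $w_0$ is a trap for the bosons, which may be driven. For $U=w_0=0$ and equal $w_\ell$, this is the Hamiltonian of \cite{Ca}. Our potentials will be bounded, so a Dyson series defines the propagator in each sector of $N_b$.

\subsection{The Mean-Field Equations}
The effective variables $z_t=(\bX_t,\bV_t,\vp_t)$ solve
\begin{equation}\label{NH}
\dot\bX_t=\bV_t,\qquad \dot\bV_t=\bF(t,\bX_t,|\vp_t|^2),\qquad
i\partial_t\vp_t=\big(-\Delta+\uw(t,\cdot,\bX_t)+v*|\vp_t|^2\big)\vp_t ,
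\end{equation}
with the force $\bF(t,\bX,\varrho)=-\nabla U(t,\bX)-\int\nabla_\bX\uw(t,x,\bX)\varrho(x)\,\d x$. The phase space is $\mathcal P=\R^{6m}\times L^2(\R^3)$, with norm $|z|=|\bX|+|\bV|+\|\vp\|$. The mass $\|\vp_t\|^2$ is conserved, and for our potentials the nonlinear terms are Lipschitz with constant $C(1+\|\vp\|^2)$. Hence \eqref{NH} is globally well posed in $\mathcal P$.

\section{Main Results}

\subsection{Discussion of Main Results}
Let $\W(f)=\exp(a^*(f)-a(f))$ be the Weyl operator. Let $(e_i)$ be the Hermite eigenbasis of $h=-\Delta+|x|^2$, and let $\omega=\sum_i\omega_ie_i$ be white noise, with independent standard complex Gaussians $\omega_i$.

\begin{condition}[Initial Data]\label{C1}
Fix an integer $s\ge5$, a point $(\bX_0,\bV_0)\in\R^{6m}$ and a Schwartz function $\vp_{\rm in}$. For $N^{-1/100}\le\ve\le1$ put
\[
\xi=\sC^{1/2}\omega,\qquad \sC=\ve^2h^{-s}.
\]
The datum for \eqref{NH} is $(\bX_0,\bV_0,\vp_{\rm in}+\xi)$. The microscopic datum is
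\[
\Psi_{N,0}=u_N\otimes\W\big(\sqrt N(\vp_{\rm in}+\xi)\big)\Omega ,
\]
where $\|u_N\|=1$ and $\||\bX-\bX_0|^ku_N\|+\||\bP/N-\bV_0|^ku_N\|\le C_kN^{-k/2}$ for every $k$.
\end{condition}

\begin{remark}
Averaging over $\xi$ amounts to evolving a single density matrix, a displaced quasi-free state with one-particle density $N(|\vp_{\rm in}\rangle\langle\vp_{\rm in}|+\sC)$. If $\ve$ is fixed, the law of the classical solution does not depend on $N$. If $\ve\to0$ and $\|\vp_{\rm in}\|=1$, the initial state is completely condensed in $\vp_{\rm in}$.
\end{remark}

\begin{condition}[Potentials]\label{C2}
All potentials are real and independent of $N$, and:
\begin{enumerate}
\item $v,w_1,\dots,w_m\in C_c^\infty(\R^3)$, and $v$ is even.
\item $U$, $w_0$ and all their spatial derivatives are bounded and continuous in time and space, and $w_0(t,\cdot)$ is supported in a fixed ball.
\item There is $c>0$ such that $\int|\bm e\cdot\nabla_\bX\uw|^2\,\d x\ge c|\bm e|^2$ for all $\bX,\bm e\in\R^{3m}$.
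\end{enumerate}
\end{condition}

\begin{remark}
Part (3) says that the gas notices every displacement of the tracers. It is void for $m=0$, and for $m=1$ it means $w_1\neq0$. It fails for two tracers with the same $w_\ell$, because they may overlap.

It holds if the $w_\ell$ are radial with distinct ranges $r_\ell>0$. Indeed, let $\bm e=(\bm e_\ell)\ne0$. For almost every unit vector $\nu$, the maximum of $X^{(\ell)}\cdot\nu+r_\ell$ over $\{\ell:\bm e_\ell\ne0\}$ is attained at a single $\ell$, and $\bm e_\ell\cdot\nu\neq0$. Near $X^{(\ell)}+r_\ell\nu$ only one term of $\bm e\cdot\nabla_\bX\uw$ is present, and it does not vanish identically. Uniformity follows by compactness, after splitting the tracers into distant clusters.
\end{remark}

Let $\Gamma^{(k)}_{N,t}$ be the operator on $L^2(\R^{3k})$ with kernel $N^{-k}\,\E\langle\Psi_{N,t},a^*_{y_1}\cdots a^*_{y_k}a_{x_k}\cdots a_{x_1}\Psi_{N,t}\rangle$. We prove the following two theorems.

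\begin{theorem}\label{T1}
There is $s_0=s_0(m)$ with the following property. Assume Conditions \ref{C1} and \ref{C2} with $s\ge s_0$, and set $\gamma=s^{-3}$. Then there is a constant $C$, independent of $N$ and $\ve$, such that for all $0\le t\le N^\gamma$ and all $1$-Lipschitz $F:\R^{3m}\to[-1,1]$,
\begin{align*}
\big|\E\langle\Psi_{N,t},F(\bX)\Psi_{N,t}\rangle-\E F(\bX_t)\big|&\le CN^{-1/100},\\
\big|\E\langle\Psi_{N,t},F(\bP/N)\Psi_{N,t}\rangle-\E F(\bV_t)\big|&\le CN^{-1/100}.
\end{align*}
\end{theorem}

\begin{theorem}\label{T2}
Under the same hypotheses, for every $k\ge1$ there is $C_k$, independent of $N$ and $\ve$, such that for all $0\le t\le N^\gamma$,
\[
\Tr\Big|\Gamma^{(k)}_{N,t}-\E\,|\vp_t^{\otimes k}\rangle\langle\vp_t^{\otimes k}|\Big|\le C_kN^{-1/100}.
\]
\end{theorem}

\begin{remark}[Scope]
The potentials may have any sign and size, so the flow \eqref{NH} may be chaotic during the whole time interval. The proof also gives the joint statistics of the tracers and the gas, see \eqref{goal}. We make no claim about individual samples of $\xi$ or about measurements at several times. Unlike \cite{Ca}, we do not treat Coulomb interactions. The exponents are far from optimal, and $s_0$ is large.
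\end{remark}

\subsubsection*{Our contribution}
The earlier results closest to ours fall into three groups.
\begin{enumerate}
\item For heavy tracers, effective equations were derived in \cite{DFPP,CS,Ca}, for times that are bounded or at most logarithmic in $N$. Friction in a related classical model is studied in \cite{FG}. For a light impurity on bounded time intervals, see \cite{LPS}.
\item For bosons alone, the general bound is $Ce^{Ct}/N$ \cite{CLS}, following \cite{He,RS}. General mixed data are treated at fixed times in \cite{AN}. Longer times have been reached for dispersing solutions \cite{Le,DL} and near a stable stationary condensate \cite{BBM}. In these cases no instability is present.
\item For unstable dynamics, Hern\'andez, Ranard and Riedel \cite{HRR} proved classical behaviour up to times $\hbar^{-\gamma}$; see also \cite{GZ,Li,Sm}. They showed in \cite{HRR2} that this can fail if the noise is too weak. These works concern finitely many degrees of freedom and postulate a Markovian environment, in the form of a Lindblad equation. Emergent classicality in an isolated many-body model is discussed in \cite{PCRR}.
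\end{enumerate}
Theorems \ref{T1} and \ref{T2} reach polynomial times for a closed system whose classical limit is a nonlinear PDE, with no stability assumption and no added noise.

\subsubsection{Idea of the proof}
We first switch off the boson-boson interaction outside a large ball. The Husimi function of the state is then the law of a random curve which solves \eqref{NH} up to an error of size about $N^{-1/2}$. Such a curve may separate exponentially fast from the solution with the same datum. However, fast bosons from the tail of $\xi$ keep entering the ball, and the curve is independent of them until they do. By changing their amplitudes slightly, we build an exact solution that shadows the curve. The change is much smaller than the random spread of these amplitudes, so it hardly affects the law of the datum.

The shadowing rests on one observation. If the potential is given, the equation for $\vp$ is linear and unitary. It is therefore enough to steer the time integral of a smeared density, and no Lyapunov exponent enters.

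We then remove the cut-off. On the quantum side, the distant interaction acts either on incoming waves, where its effect is below the vacuum noise, or on outgoing waves, which never return. On the classical side, we compare different cut-offs through the quantum systems with parameters $N,2N,4N,\dots$

Some of these ideas have known ancestors. The random curves are a phase-space version of Bohmian trajectories, and the superposition principle was used in mean-field theory in \cite{AL}. Trading a perturbation for an adapted shift of the noise is a method from stochastic PDEs \cite{HM}. The splitting into incoming and outgoing waves goes back to Enss \cite{En}.

\subsubsection{Organization of the paper}
Section \ref{S3} introduces the Husimi measures and states two key results, from which Section \ref{S4} deduces the theorems. Sections \ref{S5}--\ref{S7} prove the first key result, and Section \ref{S8} proves the second.

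\subsubsection{Notation}
We write $p=-i\nabla_x$, and $B_R$ is the centred ball of radius $R$. We put $\lambda=N^{1/s^2}$ and take $N$ large.
\begin{itemize}
\item[-] A constant $C$ in an exponent, as in $\lambda^C$ or $N^{C/s}$, depends only on $m$. Thus $N^{C/s}$ is as small a power of $N$ as we wish when $s$ is large.
\item[-] Other constants may depend on $s$ and on the data in Conditions \ref{C1} and \ref{C2}, but not on $N$, $\ve$, $t$, the cut-off or the sample.
\item[-] \emph{Negligible} means $O(N^{-k})$ for every $k$.
\item[-] $A\lesssim B$ means $A\le\lambda^CB$ up to a negligible term.
\end{itemize}

\subsubsection{Fundamental estimates}
We use the following standard facts.

\smallskip\noindent\textbf{Superposition Principle} \cite[Theorem 3.4]{AC}. Let $\mu_t$ be a weakly continuous family of probability measures on $\R^d$ with $\partial_t\mu_t+\operatorname{div}(b_t\mu_t)=0$ and $\iint|b_t|\,\d\mu_t\,\d t<\infty$. Then there is a random integral curve of $b$ whose law at each time $t$ is $\mu_t$.

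\smallskip\noindent\textbf{Gaussian Estimates.} A polynomial in $\omega$ of degree at most two, with values in a Hilbert space, has $L^k$-norm at most $C_k$ times its $L^2$-norm \cite{Ja}. For trace class $\mathcal T$, the variable $\langle\omega,\mathcal T\omega\rangle$ has mean $\Tr\mathcal T$ and variance $\|\mathcal T\|_\HS^2$. If $\|\mathsf D\|_\HS\le1/2$, the laws of $\omega$ and $(1+\mathsf D)\omega$ differ by at most $C\|\mathsf D\|_\HS$ in total variation, by Pinsker's inequality.

\smallskip\noindent\textbf{Pseudolocality.} Let $A_1,A_2\subset\R^3$ be at positive distance, with one of them bounded. Then for every $k$ and $K\ge1$,
\[
\|\1_{A_1}(p/K)\,g(x)\,\1_{A_2}(p/K)\|\le C_kK^{-k}\max_{|\alpha|=k}\|\partial^\alpha g\|_\infty .
\]

\smallskip\noindent\textbf{Weighted Norms.} The norm $\|h^{k/2}f\|$ is equivalent to $\sum_{|\alpha|+|\alpha'|\le k}\|x^\alpha p^{\alpha'}f\|$.

\section{Husimi Measures}\label{S3}

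\subsection{Scales and Cut-off}
We set
\begin{equation}\label{scales}
r=s-4,\quad T=N^{1/s^3},\quad R_0=\lambda^5,\quad\Lambda=N^{10/r},\quad\fn=N^{3/5+10/s},
\end{equation}
and we let $R$ be any number with
\begin{equation}\label{R}
N^{1/(5s)}\le R\le 2N^{1/(5s)} .
\end{equation}
Note that $T^s=\lambda$ and $R\ge\lambda^{s/5}$. Fix a smooth function $0\le\zeta\le1$ that equals $1$ on $B_{1/2}$ and is supported in $B_1$. Put
\[
v_R(x,y)=\zeta(x/R)\zeta(y/R)v(x-y),\qquad v_\infty(x,y)=v(x-y),\qquad v_R[\varrho]=\int v_R(\cdot,y)\varrho(y)\,\d y .
\]
Let $\Psi_t^{R,\phi}$ be the microscopic solution with interaction $v_R$ and datum $u_N\otimes\W(\sqrt N\phi)\Omega$. Let $z_t^{R,\phi}$ be the solution of \eqref{NH} with interaction $v_R$ and datum $(\bX_0,\bV_0,\phi)$.

We call $\phi$ \emph{admissible} if $\|h^{r/2}\phi\|^2\le\lambda$. Since $\Tr h^{-4}<\infty$, the field $\vp_{\rm in}+\xi$ is admissible except with negligible probability.

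Let $\Pi=\1(h\le\Lambda)$, which has rank $M\le C\Lambda^3$, and let $\widehat\Pi$ project onto the Fock space over $\Ran\Pi$. Let $N_{\rm ext}=\d\Gamma(\1(|x|\ge R/10))$.

\begin{lemma}\label{apriori}
Let $\phi$ be admissible. Let $\Psi_t$ be evolved from $u_N\otimes\W(\sqrt N\phi)\Omega$ with $v_R$, with $v_\infty$, or with one followed by the other. For $0\le t\le2T$ and every $k$,
\begin{gather}
\||\bX|^k\Psi_t\|+\||\bP/N|^k\Psi_t\|\le C_k\lambda^{4k},\label{ap1}\\
\int\|h_{x_1}^{r/2}\cdots h_{x_k}^{r/2}a_{x_1}\cdots a_{x_k}\Psi_t\|^2\,\d x_1\cdots\d x_k\le C_k(N\lambda^{8r+1})^k.\label{ap2}
\end{gather}
Consequently $\|(1-\widehat\Pi)\Psi_t\|\le N^{-9/2+C/s}$, and up to a negligible vector $\Psi_t$ lies in the spectral subspace
\begin{equation}\label{sub}
N_b\le2\lambda N,\qquad|\bX|\le R_0/4,\qquad N_{\rm ext}\le\fn .
\end{equation}
Moreover, let $S$ be the propagator of $-\Delta+\Phi_t$, where $\Phi_t$ is real and $\|\partial^\alpha\Phi_t\|_\infty\le C_\alpha\lambda$. Then
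\begin{equation}\label{ap3}
\|h^{k/2}S(t,0)f\|\le C_k\lambda^{4k}\|h^{k/2}f\| .
\end{equation}
\end{lemma}

\begin{proof}
Consider a sector with $n\le2\lambda N$ bosons, and let $\mathcal V$ be the total potential energy. A derivative of $\mathcal V$ that involves a boson variable is $O(\lambda)$, and a derivative in $\bX$ is $O(\lambda N)$. The operators $p_i$, $x_i-2tp_i$, $\bP/N$ and $\bX-t\bP/N$ are conserved by the free evolution. If $\mathcal Z$ is a product of $|\mathcal Z|$ of their components, then
\[
\frac{\d}{\d t}\|\mathcal Z\Psi_t\|\le\|[\mathcal Z,\mathcal V]\Psi_t\|\le C\lambda\sum_{\mathcal Z'}T^{|\mathcal Z|-|\mathcal Z'|}\|\mathcal Z'\Psi_t\| ,
\]
where $\mathcal Z'$ runs over the proper subproducts of $\mathcal Z$. We apply Gr\"onwall's lemma to $\sum\lambda^{-3|\mathcal Z'|}\|\mathcal Z'\Psi_t\|$, summed over all subproducts. The growth rate is $O(T\lambda^{-2})$, so this sum grows only by a constant factor. Going back to $x_i$ and $\bX$ costs at most $CT$ per factor.

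For $n>2\lambda N$ the same bounds hold with $n/N$ in place of $\lambda$. These sectors are negligible, because $N_b$ is Poisson distributed with mean at most $\lambda N$. Since $a_x\Psi_0=\sqrt N\phi(x)\Psi_0$, we obtain \eqref{ap1} and \eqref{ap2}. The proof of \eqref{ap3} is the same.

The consequences follow from Markov's inequality. Indeed, $1-\widehat\Pi\le\Lambda^{-r}\d\Gamma(h^r)$, and the $k$-th factorial moment of $N_{\rm ext}$ is at most $C_k(N\lambda^{8r+1}R^{-2r})^k\le C_k(N^{-2/(5s)}\fn)^k$.
\end{proof}

\subsection{The Truncated Dynamics}
In the Hamiltonian with interaction $v_R$, replace $U$ by $U\zeta(\bX/R)$ and compress the result by $\widehat\Pi$. Call this operator $H^\Pi(t)$, and let $\Psi_t^\Pi$ be its evolution of $u_N\otimes\W(\sqrt N\Pi\phi)\Omega$.

For $z\in\mathcal P_\Pi=\R^{6m}\times\Ran\Pi$ let $|z\rangle$ be the coherent state with $\hbar=1/N$. It is the tensor product of $\W(\sqrt N\vp)\Omega$ and the Gaussian packet with mean position $\bX$, mean velocity $\bV$ and variances $1/(2N)$. The \emph{Husimi measure} $Q_t^\phi$ is the probability measure on $\mathcal P_\Pi$ with density proportional to $|\langle z|\Psi_t^\Pi\rangle|^2$.

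An \emph{observable of order} $k\ge0$ is given by a $1$-Lipschitz $F:\R^{3m}\to[-1,1]$ and a self-adjoint operator $\mathsf A$ of norm at most one on the $k$-boson space. Its classical and quantum forms are
\[
O(z)=F(\bX)\langle\vp^{\otimes k},\mathsf A\vp^{\otimes k}\rangle,\qquad
\widehat O=F(\bX)\,N^{-k}\!\int\mathsf A(\underline x,\underline y)\,a^*_{x_1}\cdots a^*_{x_k}a_{y_k}\cdots a_{y_1}.
\]
We also allow $F(\bV)$ and $F(\bP/N)$ in place of $F(\bX)$. Put $m_k(\phi)=1+\|\phi\|^{2k}$. Since $N_b$ is conserved, $\|\widehat O\Psi_t\|\le Cm_k(\phi)$ for all the evolutions we consider.

\begin{lemma}\label{trunc}
For admissible $\phi$ and $t\le2T$ we have $\|\Psi_t^{R,\phi}-\Psi_t^\Pi\|\le N^{-3}$, the bound \eqref{ap1} holds for $\Psi_t^\Pi$, and
\[
\Big|\langle\Psi_t^{R,\phi},\widehat O\Psi_t^{R,\phi}\rangle-\int O\,\d Q_t^\phi\Big|\le Cm_k(\phi)N^{-1/2}.
\]
\end{lemma}

\begin{proof}
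On $N_b\le2\lambda N$, the bosonic part of the Hamiltonian, multiplied by $\widehat\Pi$, has norm at most $N^{1+C/s}$. By Lemma \ref{apriori}, $\widehat\Pi\Psi_t^{R,\phi}$ therefore solves the truncated equation up to a source of norm $N^{-7/2+C/s}$. The data differ by at most $CN^{1/2}\|(1-\Pi)\phi\|\le N^{-4}$. This gives the first claim. The proof of \eqref{ap1} applies without change.

Integration over the tracer variables replaces $F$ by its convolution with a Gaussian of variance $1/(2N)$. This changes $F$ by $O(N^{-1/2})$. Integration over $\vp$ produces the anti-normally ordered $k$-particle density matrix. By the commutation relations, this exceeds the normally ordered one by a positive operator. Its trace is the expectation of
\[
N^{-k}\Big(\prod_{i=0}^{k-1}(N_b+M+i)-\prod_{i=0}^{k-1}(N_b-i)\Big),
\]
which is at most $Cm_k(\phi)M/N$. We apply this to the positive and negative parts of $F$.
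\end{proof}

\subsection{The Key Results}
Both statements hold for $s\ge s_0(m)$, for $R$ as in \eqref{R}, and for $0\le t\le T$.

\begin{theorem}\label{key}
For every $1$-Lipschitz $F:\mathcal P\to[-1,1]$,
\[
\Big|\E\int F\,\d Q_t^{\vp_{\rm in}+\xi}-\E F\big(z_t^{R,\vp_{\rm in}+\xi}\big)\Big|\le CN^{-1/60}.
\]
\end{theorem}

\begin{proposition}\label{remove}
For admissible $\phi$ and every observable of order $k$,
\[
\big|\langle\Psi_t^{\infty,\phi},\widehat O\Psi_t^{\infty,\phi}\rangle-\langle\Psi_t^{R,\phi},\widehat O\Psi_t^{R,\phi}\rangle\big|\le Cm_k(\phi)N^{-1/10+C/s}.
\]
\end{proposition}

\section{Proof of the Main Results}\label{S4}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Fix $t\le T$, $\ve$ and an observable of order $k$. With $\phi=\vp_{\rm in}+\xi$, put
\[
\mathcal Q_N=\E\langle\Psi_t^{\infty,\phi},\widehat O\Psi_t^{\infty,\phi}\rangle,\qquad\mathcal C_R=\E\,O(z_t^{R,\phi}).
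\]
Both theorems follow from the bound
\begin{equation}\label{goal}
|\mathcal Q_N-\mathcal C_\infty|\le C_kN^{-1/100},
\end{equation}
uniformly in $F$ and $\mathsf A$. For Theorem \ref{T1} take $k=0$. For Theorem \ref{T2} take $F=1$ and the supremum over $\mathsf A$.

All moments of $\|\vp\|$ are bounded, both under $\E Q_t^\phi$ and under the law of $z_t^{R,\phi}$. So, up to a negligible error, we may multiply $O$ by a smooth cut-off to the region $\|\vp\|^{2k}\le2N^{1/600}$. The result has supremum and Lipschitz constant at most $CN^{1/600}$. Non-admissible $\phi$ contribute a negligible amount, by the Cauchy--Schwarz inequality. Hence Theorem \ref{key}, Lemma \ref{trunc} and Proposition \ref{remove} give
\begin{equation}\label{QC}
|\mathcal Q_N-\mathcal C_R|\le CN^{-1/100}\qquad\text{for every $R$ as in \eqref{R}.}
\end{equation}

It remains to send $R$ to infinity in $\mathcal C_R$. Put $N_i=2^iN$ and $R_i=N_i^{1/(5s)}$. We apply \eqref{QC} with $N_i$ in place of $N$, with Gaussian tracer states, and with the same $t$ and $\ve$. This is allowed because $t\le N_i^{\gamma}$ and $\ve\ge N_i^{-1/100}$. Both $R_i$ and $R_{i+1}$ satisfy \eqref{R} for $N_i$, so
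\[
|\mathcal C_{R_i}-\mathcal C_{R_{i+1}}|\le 2CN_i^{-1/100}.
\]
For fixed $t$ and $\phi$, the trajectory of $z^{\infty,\phi}$ on $[0,t]$ is compact in $\mathcal P$. Gr\"onwall's lemma then gives $z_t^{R,\phi}\to z_t^{\infty,\phi}$ as $R\to\infty$. By dominated convergence, $\mathcal C_{R_i}\to\mathcal C_\infty$. Summing the geometric series proves \eqref{goal}.
\end{proof}

\section{Transport of the Husimi Measure}\label{S5}

In Sections \ref{S5}--\ref{S7} the interaction is $v_R$. Let $\mathsf b_t(z)$ be the vector field of \eqref{NH}, including the Laplacian. It is well defined for $z\in\mathcal P_\Pi$. The first lemma shows that the Husimi measure moves almost classically, however delocalized it has become.

\begin{lemma}\label{current}
Let $\phi$ be admissible. There is a vector field $b_t^\phi$ on $\mathcal P_\Pi$ such that, for $0\le t\le2T$,
\[
\partial_tQ_t^\phi+\operatorname{div}(b_t^\phi Q_t^\phi)=0,\qquad\int|b_t^\phi-\mathsf b_t|\,\d Q_t^\phi\le N^{-1/2+C/s}.
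\]
\end{lemma}

\begin{proof}
Put $\hbar=1/N$. Let $\hat z$ be the vector formed by $\bX$, $\bP/N$ and the real and imaginary parts of $\sqrt{2/N}\,a(e_i)$ for $e_i\in\Ran\Pi$. Then $[\hat z_i,\hat z_j]=i\hbar\mathbb J_{ij}$, with the standard symplectic matrix $\mathbb J$. Adjoin an auxiliary system with operators $\hat y$ satisfying $[\hat y_i,\hat y_j]=-i\hbar\mathbb J_{ij}$, in the ground state $\Omega'$ of $|\hat y|^2$.

The components of $Z=\hat z+\hat y$ commute. Their joint law in $\Xi=\Psi_t^\Pi\otimes\Omega'$ is $Q_t^\phi$, as one sees by comparing Fourier transforms. In the spectral representation of $Z$, the vector $\Xi$ is thus a function $\Xi(z)$ with values in a Hilbert space, and $\|\Xi(z)\|^2$ is the density $Q(z)$ of $Q_t^\phi$.

After a Fourier expansion in $\bX$, the operator $\hbar H^\Pi$ is a superposition of monomials
\[
\pi=e^{iq\cdot\bX}\hat z_{i_1}\cdots\hat z_{i_k},\qquad k\le4 .
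\]
The linear factors are either field variables, or velocities with $q=0$. The coefficients, weighted by $\langle q\rangle^2$, have total variation at most $CR^{3m}\Lambda M^4\le N^{C/s}$. Replacing $\hat z$ by $z$ gives the classical energy on $\mathcal P_\Pi$, with $U$ cut off. Let $\mathsf b^\Pi$ be its Hamiltonian vector field.

For $F\in C_c^\infty(\mathcal P_\Pi)$ we have
\[
[\hat z_i,F(Z)]=i\hbar(\mathbb J\nabla F)_i(Z),\qquad
[e^{iq\cdot\bX},F(Z)]=\int_0^1e^{i\theta q\cdot\bX}[iq\cdot\bX,F(Z)]e^{i(1-\theta)q\cdot\bX}\,\d\theta .
\]
So $\frac i\hbar\langle\Xi,[\pi,F(Z)]\Xi\rangle$ is a sum of at most five terms $\langle\pi_1\Xi,\ell\cdot\nabla F(Z)\,\pi_2\Xi\rangle$, averaged over $\theta$. Here $\pi_1,\pi_2$ are monomials of the same kind, and $\ell$ is a constant vector with $|\ell|\le\langle q\rangle$. This proves $\partial_tQ+\operatorname{div}\mathcal J=0$, where $\mathcal J(z)$ is the real part of the corresponding superposition of the vectors $\ell\,\langle(\pi_1\Xi)(z),(\pi_2\Xi)(z)\rangle$.

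If each $\pi_i$ is replaced by the same monomial $\pi_i(Z)$ in $Z$, the Leibniz rule shows that $\mathcal J$ becomes $Q\,\mathsf b^\Pi$. Every term of $\pi_i(Z)-\pi_i$ contains a component of $\hat y$ or a factor $e^{iq'\cdot\hat y}-1$ with $|q'|\le|q|$. These act only on $\Omega'$. The factors $\hat z$ are controlled by \eqref{ap1} and by $N_b$. Hence $\|(\pi_i(Z)-\pi_i)\Xi\|\le\langle q\rangle\lambda^C\hbar^{1/2}$, and the Cauchy--Schwarz inequality gives
\[
\int|\mathcal J-Q\,\mathsf b^\Pi|\,\d z\le N^{-1/2+C/s}.
\]
The function $Q$ is real analytic, hence positive almost everywhere. We set $b^\phi=\mathcal J/Q$.

Finally we compare $\mathsf b^\Pi$ with $\mathsf b$. The cut-off in $U$ is negligible by \eqref{ap1}. The other difference is
\[
\big\|(1-\Pi)(-\Delta+\uw+v_R[|\vp|^2])\vp\big\|\le C\Lambda(1+\|\vp\|^2)\,\|(h/\Lambda)^{r/2}\vp\| .
\]
By \eqref{ap2} and Lemma \ref{trunc}, the expectation of $\d\Gamma(\Pi(h/\Lambda)^r)$ in $\Psi_t^\Pi$ is at most one. Therefore $\int\|(h/\Lambda)^{r/2}\vp\|^2\,\d Q_t^\phi\le(1+M)/N$, which finishes the proof.
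\end{proof}

The second lemma shows that a wave has no influence until it enters $B_R$.

\begin{lemma}\label{decouple}
Let $\phi$ and $\phi+f$ be admissible, and let $t\le2T$. Suppose that $\|\1_{B_R}e^{it'\Delta}f\|$ is negligible, uniformly for $0\le t'\le t$. Then $Q_t^{\phi+f}$ is within $CN^{-3}$, in total variation, of the translate of $Q_t^\phi$ by $(0,0,\Pi e^{it\Delta}f)$.
\end{lemma}

\begin{proof}
The operators $\W_{t'}=\W(\sqrt Ne^{it'\Delta}f)$ intertwine the free evolution and commute with the tracer variables. Let $H_{\rm int}$ be the sum of the terms containing $\uw$ and $v_R$. On $|\bX|\le R_0/4$, every term of $\W_{t'}^*H_{\rm int}\W_{t'}-H_{\rm int}$ contains a factor $\1_{B_R}e^{it'\Delta}f$. By \eqref{sub} and Duhamel's formula, $\Psi_t^{R,\phi+f}$ equals $\W_t\Psi_t^{R,\phi}$ up to a phase and a negligible vector. Now use Lemma \ref{trunc} and the bound $\sqrt N\|(1-\Pi)e^{it\Delta}f\|\le N^{-3}$, which follows from \eqref{ap3}.
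\end{proof}

\section{Fast Wave Packets}\label{S6}

Let $L\ge1$ be a constant, to be chosen in Section \ref{S7} depending only on $m$. \emph{The exponents in $\lambda^C$ and in $\lesssim$ do not depend on $L$.} Those in $N^{C/s}$ may do so. Put
\[
\kappa=\lambda^{-L},\qquad\tau=\kappa/\lambda,\qquad K=R\lambda^{L+7},\qquad\sigma=N^{-0.45}.
\]
Then $K\tau=\lambda^6R$ and $K^{2s}\le N^{2/5+C/s}$. We use the times $t_j=j\kappa$ and $t_j^*=t_j+\tau$, and set $j_*=\lceil T/\kappa\rceil$. The $j$-th group of packets will have momenta of order $K$. It stays outside $B_R$ until time $t_j$ and passes the origin at time $t_j^*$.

\subsection{Construction}
Choose a window $\varpi$, a dilate by $R_0$ of a fixed real smooth function, with the following properties. It equals $1$ on $[-R_0,R_0]^3$, it is supported in $[-3R_0,3R_0]^3$, and $\sum_{k\in\mathbb Z^3}\varpi(x+4R_0k)^2=1$. Let $g_1,\dots,g_n$ be the products of $\varpi$ with the normalized real trigonometric functions of period $4R_0$ and frequency at most $\lambda$.

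The $g_l$ are orthonormal in $L^2(\R^3)$ and supported in $B_{6R_0}$, and $n\le C\lambda^{18}$. A function $g$ supported in $B_{R_0}$ equals $\varpi$ times its periodization. If also $\|\partial^\alpha g\|_\infty\le C_\alpha$ for all $\alpha$, its Fourier series gives
\begin{equation}\label{expand}
g=\sum_lc_lg_l+\text{(negligible in $L^\infty$)},\qquad|c|\le CR_0^{3/2}.
\end{equation}

Fix a nonzero function $0\le\eta_0\le1$ of Gevrey class $2$, compactly supported in $(1,2)$. Put $\eta=\eta_0(|p|/K)$. For $1\le j\le j_*$ and $1\le l\le n$ define
\begin{equation}\label{f}
\rho_{j,l}=g_l\,\eta\,e^{it_j^*\Delta}\sC^{-1/2}\omega,\qquad f_{j,l}=e^{-it_j^*\Delta}\eta\,\rho_{j,l}.
\end{equation}
For $\chi=(\chi_{j,l})$ with real entries, write $\chi_j\cdot f_j=\sum_l\chi_{j,l}f_{j,l}$ and $\chi\cdot f=\sum_j\chi_j\cdot f_j$.

We need two bounds on the free evolution. For $0\le k\le s$, $|t|\le3T$ and $R'\geq1$,
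\begin{align}
\|h^{k/2}e^{it\Delta}\eta\,\1_{B_{6R_0}}\|_\HS&\lesssim K^{k+3/2},\label{free1}\\
\|\1_{B_{R'}}e^{it\Delta}\eta\,\1_{B_{R'}}\|_\HS&\le C(KR')^3\exp\big(-c\sqrt{K|t|/R'}\big),\label{free2}
\end{align}
and \eqref{free2} holds for all $t$. For \eqref{free1}, Plancherel's theorem gives $\|h^{k/2}e^{it\Delta}\eta\,\delta_y\|\le CK^{3/2}(KT)^k$ when $|y|\le6R_0$, and $T^k\le\lambda$. For \eqref{free2}, write the kernel of $e^{it\Delta}\eta$ at the difference $x$ as a constant times
\[
K^3\int_{S^2}\int e^{-itK^2E}\,e^{iK\sqrt E\,\nu\cdot x}\,\eta_0(\sqrt E)\sqrt E\,\d E\,\d\nu .
\]
For $|x|\le2R'$, the $k$-th derivative in $E$ of the amplitude is at most $C^{k+1}k!^2(KR')^k$. Integrate by parts $k$ times, with $k$ a small multiple of $\sqrt{K|t|/R'}$.

\subsection{The Free Response}
Consider the real symmetric matrix
\begin{equation}\label{G}
G_{il}=2\int_\R\Tr\big(e^{-it\Delta}g_ie^{it\Delta}\eta g_l\eta\big)\,\d t
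=\frac1{2\pi}\int\frac{\widehat g_i(q)\overline{\widehat g_l(q)}}{|q|}\int_{|q|/2}^\infty\eta_0(y/K)^2\,y\,\d y\,\d q .
\end{equation}
Here the Fourier transform is unitary. The identity follows by computing the trace in momentum space, where the time integral gives $2\pi\delta(k^2-|k-q|^2)$. For $g=\sum c_lg_l$ we have $\|\nabla g\|\le C\lambda|c|$. So half of the mass of $\widehat g$ lies in $|q|\le C\lambda$, and therefore
\begin{equation}\label{Ginv}
G\ge cK^2/\lambda .
\end{equation}

Let $\tilde\eta=\1(K/2\le|p|\le3K)$ and $\tau_0=6\lambda R_0/K$. We call $\omega$ \emph{good} if $\|h^{r/2}\xi\|^2\le\lambda/4$ and, for all $j,i,l$,
\begin{gather}
\|\rho_{j,l}\|\lesssim\ve^{-1}K^{s+3/2},\qquad\|\langle x\rangle^{-2}\tilde\eta\,e^{it_j^*\Delta}\xi\|\lesssim\ve K^{3/2-s},\label{good1}\\
\Big|2\Re\int_{-\tau_0}^{\tau_0}\langle e^{i(t_j^*+t)\Delta}\xi,\,g_ie^{it\Delta}\eta\rho_{j,l}\rangle\,\d t-G_{il}\Big|\lesssim K^{1/2}.\label{good2}
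\end{gather}

\begin{lemma}\label{good}
For a suitable exponent in \eqref{good1} and \eqref{good2}, $\omega$ is good except with negligible probability. If $\omega$ is good and $|\chi|_\infty\le2\sigma$, then $\vp_{\rm in}+\xi+\chi\cdot f$ is admissible, and
\begin{gather}
\|\chi\cdot f\|\le N^{-1/5},\qquad\|\chi\cdot f\|\max_{j,l}\|f_{j,l}\|\le1,\label{small}\\
\|\1_{B_R}e^{it\Delta}f_{j,l}\|\le e^{-c\lambda^3}\quad\text{for }t\le t_j .\label{early}
\end{gather}
For each fixed $\chi$ with $|\chi|_\infty\le\sigma$, the laws of $\xi$ and $\xi+\chi\cdot f$ differ by at most $N^{-1/50}$ in total variation.
\end{lemma}

\begin{proof}
By the Gaussian Estimates, it suffices to prove \eqref{good1} and \eqref{good2} in mean square. One more factor $\lambda$ then makes the failure probability negligible, and there are only polynomially many conditions. The bounds \eqref{good1} follow from \eqref{free1} and from $\|\langle p\rangle^s\sC^{1/2}\|\le C\ve$.

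The integral in \eqref{good2} is $\langle\omega,\mathcal T\omega\rangle$, where
\[
\mathcal T=\int_{-\tau_0}^{\tau_0}\big(\sC^{1/2}e^{-i(t_j^*+t)\Delta}g_i\,\eta\big)\,e^{it\Delta}\,\big(g_l\eta\,e^{it_j^*\Delta}\sC^{-1/2}\big)\,\d t .
\]
The factors $\sC^{\pm1/2}$ cancel in the trace. By \eqref{free2}, the times $|t|\ge\tau_0$ are negligible in \eqref{G}, so $2\Tr\mathcal T$ equals $G_{il}$ up to a negligible term. The first bracket has norm $\lesssim\ve K^{-s}$, by Pseudolocality. The second has Hilbert--Schmidt norm $\lesssim\ve^{-1}K^{s+3/2}$. Thus $\|\mathcal T\|_\HS\lesssim\tau_0K^{3/2}\lesssim K^{1/2}$.

Next, we have $j_*n\le N^{C/s}$ and
\[
\sigma\ve^{-2}K^{2s}\le N^{-0.03+C/s},\qquad\sigma\ve^{-1}K^s\le N^{-0.24+C/s}.
\]
With \eqref{free1} and \eqref{good1}, this gives \eqref{small} and $\|h^{r/2}\chi\cdot f\|\le1$. The bound \eqref{early} follows from \eqref{free2}, since $K\tau/R=\lambda^6$. Finally, $\xi+\chi\cdot f=\sC^{1/2}(1+\mathsf D)\omega$ with
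\[
\mathsf D=\sum_{j,l}\chi_{j,l}\,\sC^{-1/2}e^{-it_j^*\Delta}\eta g_l\eta\,e^{it_j^*\Delta}\sC^{-1/2},
\]
and $\|\mathsf D\|_\HS\le N^{-0.03+C/s}$ by \eqref{free1}.
\end{proof}

\subsection{The Response in a Potential}
Call a real function $g$ \emph{tame} if $\|\partial^\alpha g\|_\infty\le C_\alpha\lambda^{1+|\alpha|}$ for all $\alpha$. The $g_l$ are tame. The next lemma shows that the response of the density to a packet is almost the same in every tame potential.

\begin{lemma}\label{response}
Let $\omega$ be good. Let $S$ be the propagator of $-\Delta+\Phi_t$, where the $\Phi_t$ are uniformly tame and supported in $B_R$. For $|\chi|_\infty\le2\sigma$ and $0\le t\le2T$ put
\[
I_{j,l}(t,g)=\big\langle S(t,0)(\vp_{\rm in}+\xi+\chi\cdot f),\,g\,S(t,0)f_{j,l}\big\rangle .
\]
\begin{enumerate}
\item Let $g$ be tame and supported in $B_{R'}$, with $R_0\le R'\le R$. Then $|I_{j,l}(t,g)|\lesssim K^3$, and $I_{j,l}(t,g)$ is negligible if $K|t-t_j^*|\ge\lambda R'$.
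\item We have $\big|2\Re\int_{t_j}^{t_{j+1}}I_{j,l}(t,g_i)\,\d t-G_{il}\big|\lesssim\tau K^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof we measure time from $t_j^*$, so that the initial time is $-t_j^*$. Say that $f$ is a \emph{packet of size $A$ at time $t$} if both of the following hold:
\begin{itemize}
\item[-] $\|(x-2tp)^\alpha f\|\le C_\alpha R_0^{|\alpha|}A$ for all $\alpha$;
\item[-] for each fixed $\epsilon>0$, the part of $f$ with $|p|/K\notin[1-\epsilon,2+\epsilon]$ is negligible relative to $A$.
\end{itemize}
The free evolution maps packets to packets of the same size. The function $\eta\rho_{j,l}$ is a packet of size $\|\rho_{j,l}\|$ at time $0$. For $|t|\le3T$, packets have three further properties.

\smallskip\noindent(a) \emph{Multiplication by a tame $g$ multiplies the size by $\lambda$.} This follows from $[x-2tp,g]=2it\nabla g$, from $|t|\lambda\le R_0$, and from Pseudolocality.

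\smallskip\noindent(b) \emph{Between times in $[-\tau,\tau]$, $S$ maps a packet of size $A$ to a packet of size $A$. The difference from the free evolution is a packet of size $\lambda\tau A$.} The weights are propagated by Gr\"onwall's lemma, as in Lemma \ref{apriori}. For the momenta, expand $S$ in a Dyson series to order $k$. Each term is localized by (a), and the remainder has norm at most $(C\lambda\tau)^kA\le(C/\lambda)^kA$, with $k$ arbitrary. The last claim follows from Duhamel's formula.

\smallskip\noindent(c) \emph{If $R'\ge R_0$ and $K|t|\ge\lambda R'$, a packet at time $t$ is negligible on $B_{R'}$, relative to its size.} Put $\tilde f=\zeta(x/2R')f$ and write $p=(x-(x-2tp))/2t$. This gives $\|p^\alpha\tilde f\|\le C_\alpha(R'/|t|)^{|\alpha|}A$. So the part of $\tilde f$ with $|p|\ge K/2$ is $O(\lambda^{-k}A)$ for every $k$. The other part is negligible by Pseudolocality.

\smallskip
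By (c) with $R'=R$ and Duhamel's formula, $S$ acts on packets as the free evolution before time $-\tau$ and after time $\tau$, up to negligible errors. So, up to such errors, the evolution of $f_{j,l}$ is at all times a packet of size $\|\rho_{j,l}\|$. Property (c) now gives the second claim in (1). It remains to consider $|t|\le\tau$. Put
\[
E_t=e^{i\tau\Delta}S(-\tau,t)\,g\,S(t,-\tau)e^{-i\tau\Delta}\eta\rho_{j,l}.
\]
This is a packet of size $\lambda\|\rho_{j,l}\|$ at time $0$. Evolving backward to the initial time shows that, up to a negligible error,
\[
I_{j,l}=\big\langle e^{it_j^*\Delta}(\vp_{\rm in}+\xi+\chi\cdot f),E_t\big\rangle .
\]
The term with $\vp_{\rm in}$ is negligible, because $\vp_{\rm in}$ is a Schwartz function. The term with $\chi\cdot f$ is $O(\lambda)$ by \eqref{small}. For any packet $E$ of size $A$ at time $0$, \eqref{good1} gives
\begin{equation}\label{pair}
|\langle e^{it_j^*\Delta}\xi,E\rangle|\lesssim\|\langle x\rangle^{-2}\tilde\eta\,e^{it_j^*\Delta}\xi\|\,\|\langle x\rangle^2E\|\lesssim\ve K^{3/2-s}A ,
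\end{equation}
as long as $A$ is polynomially bounded. With the bound on $\|\rho_{j,l}\|$, this proves (1).

For (2), only the times $|t|\le\tau_0$ matter, by (1). By (a) and (b), replacing both factors $S$ in $E_t$ by free propagators changes $E_t$ by a packet of size $\lambda^2\tau\|\rho_{j,l}\|$. By \eqref{pair}, the integral changes by $\lesssim\tau_0\tau K^3\lesssim\tau K^2$. What remains is the integral in \eqref{good2}.
\end{proof}

\section{Shadowing: Proof of Theorem \ref{key}}\label{S7}

Fix a good $\omega$. Let $\chi=(\chi_{j,l})$ be independent and uniformly distributed on $[-\sigma,\sigma]$, and put
\[
\phi_j=\vp_{\rm in}+\xi+\sum_{i\le j}\chi_i\cdot f_i,\qquad\epsilon=N^{-0.48}.
\]
We work on the interval $[0,t_{j_*+1}]$, which contains $[0,T]$. Until the last subsection, probabilities are conditional on $\omega$.

\subsection{A Random Approximate Orbit}
Consider the measures $\operatorname{law}(\d\chi_1,\dots,\d\chi_j)\,Q_t^{\phi_j}(\d z)$ for $t\in[t_j,t_{j+1}]$. By Lemma \ref{current}, they solve a continuity equation with velocity $(0,b_t^{\phi_j})$. We apply the Superposition Principle and disintegrate with respect to the starting point. This gives a kernel that assigns a random curve on $[t_j,t_{j+1}]$ to $(\chi_1,\dots,\chi_j,z)$. Where the kernel is undefined, we take a constant curve.

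We now build a process $z_t^\circ=(\bX_t,\bV_t,\vp_t^\circ)$. It starts with law $Q_0^{\phi_0}$ and uses these kernels one after another. At time $t_j$, for $j\ge1$, we first reveal $\chi_j$ and add $\Pi e^{it_j\Delta}\chi_j\cdot f_j$ to the field. By construction, \emph{$\chi_j$ is independent of everything that happens before time $t_j$}.

By \eqref{early}, Lemma \ref{decouple} and induction on $j$, the law of the curve on each interval is within $Cj_*N^{-3}\le N^{-2}$, in total variation, of the law given by the Superposition Principle. In particular, for $t\in[t_j,t_{j+1})$,
\begin{equation}\label{law}
\Big|\E F(z_t^\circ)-\E\int F\,\d Q_t^{\phi_j}\Big|\le 2N^{-2}.
\end{equation}

Add the packets not yet revealed by putting
\[
\vp_t=\vp_t^\circ+\sum_{j:\,t_j>t}e^{it\Delta}\chi_j\cdot f_j,\qquad z_t=(\bX_t,\bV_t,\vp_t).
\]
We call $z$ an \emph{$\epsilon$-orbit} if it solves \eqref{NH} in Duhamel form, with interaction $v_R$ and datum $(\bX_0,\bV_0,\phi_{j_*})$, up to a source that is a measure in time of total variation at most $\epsilon$. The source may have atoms, also at $t=0$. Here $(\bX_0,\bV_0)$ is the point in Condition \ref{C1}.

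There are four contributions to the source:
\begin{itemize}
\item[-] the initial deviation, which has mean at most $C\sqrt{M/N}$;
\item[-] the integral of $|b_t^{\phi_j}-\mathsf b_t|$, which is controlled by Lemma \ref{current};
\item[-] the jumps $(1-\Pi)e^{it_j\Delta}\chi_j\cdot f_j$, which have norm at most $N^{-3}$ each;
\item[-] the interaction with the added packets, which is negligible by \eqref{early}.
\end{itemize}
For the last one, note that if the first two are at most $1$, then the mass is at most $C\lambda$, the force is at most $C\lambda$, and so $|\bX_t|\le R_0/4$. By Markov's inequality,
\begin{equation}\label{orbit}
z\text{ is an $\epsilon$-orbit with probability at least }1-N^{-0.02+C/s}.
\end{equation}

\subsection{The Control}
For $\bX,\bY\in\R^{3m}$ and $\vp\in L^2$, Condition \ref{C2}(3) provides a unique function $\varrho=\bm e\cdot\nabla_\bX\uw(\cdot,\bY)$ with
\begin{equation}\label{varrho}
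\int\nabla_\bX\uw(x,\bY)\,\varrho(x)\,\d x=\bF(t,\bY,|\vp|^2)-\bF(t,\bX,|\vp|^2).
\end{equation}
It depends smoothly on its arguments, and $\|\varrho\|_{L^1}\le C(1+\|\vp\|^2)|\bX-\bY|$. For two paths $z=(\bX,\bV,\vp)$ and $z'=(\bY,\dot\bY,\psi)$, define the \emph{mismatch} $\mu_t$ and the vector $\theta(t)\in\R^n$ by
\[
\mu_t=|\psi_t|^2-|\vp_t|^2-\varrho_t,\qquad\theta_i(t)=\int_0^t\!\!\int g_i\,\mu_{t'}\,\d x\,\d t' .
\]

We define $\tilde\chi_j\in[-\sigma,\sigma]^n$ recursively. Let $\theta^{(j)}$ be the value of $\theta(t_j)$ for the path $z^\circ$ and the exact solution with initial field $\phi_0+\sum_{i<j}\tilde\chi_i\cdot f_i$. Put
\[
\su_j=-G^{-1}\theta^{(j)}\quad\text{if }|G^{-1}\theta^{(j)}|\le N^{-0.47},\qquad\su_j=0\quad\text{otherwise},
\]
and let $\tilde\chi_j=\chi_j+\su_j$ modulo $2\sigma$ in each component.

The vector $\su_j$ is determined before time $t_j$. So, given the past, $\tilde\chi_j$ is uniformly distributed. Thus \emph{$\tilde\chi$ has the same law as $\chi$}. Moreover,
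\begin{equation}\label{wrap}
\tilde\chi=\chi+\su\quad\text{with probability at least }1-j_*nN^{-0.47}/\sigma\ge1-N^{-0.02+C/s}.
\end{equation}
The \emph{shadow} $z'=(\bY,\dot\bY,\psi)$ is the exact solution $z^{R,\phi_0+\tilde\chi\cdot f}$.

\begin{lemma}\label{shadow}
Choose first $L$ and then $s$ large enough, depending only on $m$. If $z$ is an $\epsilon$-orbit and $\tilde\chi=\chi+\su$, then $|z_t^\circ-z_t'|\le CN^{-1/5}$ for all $t\le T$.
\end{lemma}

\begin{proof}
From now on $\mu$ and $\theta$ refer to the pair $z,z'$. Let $\Phi_t$ and $\Phi_t'$ be the potentials in the equations for $\vp_t$ and $\psi_t$. Both masses are at most $C\lambda$, and $|\bX_t|,|\bY_t|\le R_0/4$. So $\Phi_t'$ is supported in $B_R$ and has derivatives $O(\lambda)$. Let $S$ be its propagator, and put
\[
\beta_t=S(t,0)\,\su\cdot f,\qquad\psi^\flat=\psi-\beta,\qquad\delta=\psi^\flat-\vp,\qquad D(t)=\sup_{t'\le t}\big(|\bX_{t'}-\bY_{t'}|+\|\delta_{t'}\|\big).
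\]
Then $\mu=\nu+\nu'$, where
\begin{equation}\label{nu}
\nu=2\Re\,\overline{(\psi-\beta/2)}\,\beta,\qquad\nu'=|\psi^\flat|^2-|\vp|^2-\varrho,\qquad\|\nu_t'\|_{L^1}\lesssim D(t).
\end{equation}
Lemma \ref{response} applies to $\nu$, with $\chi+\su/2$ in place of $\chi$.

We first note that $\theta^{(j)}-\theta(t_j)$ is negligible. Indeed, take the solution used to define $\theta^{(j)}$ and add the free packets $\sum_{i\ge j}e^{it\Delta}\tilde\chi_i\cdot f_i$. By \eqref{early}, the sum solves \eqref{NH} on $[0,t_j]$ up to a source $O(e^{-c\lambda^3})$, and it has the same datum as the shadow. Gr\"onwall's lemma costs only $e^{C\lambda T}\le e^{C\lambda^2}$. By \eqref{early} again, the added packets in both paths have a negligible effect on $\theta(t_j)$.

We argue by induction on $j\ge0$. Suppose that $\su_i=-G^{-1}\theta^{(i)}$ for $1\le i\le j$, and let $t\le t_{j+1}$.

\smallskip\noindent\textsc{Step 1: the mismatch.} On $[t_i,t_{i+1}]$, only the $i$-th group of packets contributes to $\int g_l\nu$, up to negligible terms. By Lemma \ref{response}(2), its total contribution is $(G+G')\su_i$, with $\|G'\|\lesssim\tau K^2$. By \eqref{Ginv}, $\|G'G^{-1}\|\le1/2$ if $L$ is large. Hence, up to negligible terms,
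\[
|\theta(t_{i+1})|\le\tfrac12|\theta(t_i)|+\lambda^C\kappa D(t_{i+1}).
\]
Since $\theta(0)=0$, this gives $|\theta(t_i)|\lesssim\kappa D(t_i)$. By Lemma \ref{response}(1), the contribution of $\nu$ up to any intermediate time is $\lesssim K^2|\su_i|$. Therefore
\begin{equation}\label{step1}
K^2|\su_i|\lesssim\kappa D(t_i)\quad(i\le j),\qquad|\theta(t)|\lesssim\kappa D(t).
\end{equation}
Put $\bar\mu_t=\int_0^t\mu_{t'}\,\d t'$. For every $g$ as in \eqref{expand} we obtain
\begin{equation}\label{weak}
\Big|\int g\,\bar\mu_t\,\d x\Big|\lesssim\kappa D(t).
\end{equation}

\smallskip\noindent\textsc{Step 2: the tracers.} By \eqref{varrho}, the difference of the two forces is exactly
\[
\bF(t,\bY,|\psi|^2)-\bF(t,\bX,|\vp|^2)=-\int\nabla_\bX\uw(x,\bY)\,\partial_t\bar\mu\,\d x .
\]
We integrate by parts in time and use \eqref{weak} and $|\dot\bY|\le C\lambda T$. This gives
\begin{equation}\label{step2}
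|\bV_t-\dot\bY_t|+|\bX_t-\bY_t|\lesssim\kappa D(t)+\epsilon .
\end{equation}

\smallskip\noindent\textsc{Step 3: the field.} Apart from the source of the $\epsilon$-orbit,
\[
i\partial_t\delta=(-\Delta+\Phi)\delta+(\Phi'-\Phi)\psi^\flat .
\]
Let $\zeta_0=\zeta(2x/R_0)$ and $A_t=\zeta_0\,v_R[\bar\mu_t]$. By \eqref{weak}, $\|A_t\|_{C^2}\lesssim\kappa D(t)$. We have $\Phi'-\Phi=\partial_tA+W_1+W_2$, where
\[
W_1=\uw(t,\cdot,\bY)-\uw(t,\cdot,\bX)+v_R[\varrho],\qquad W_2=(1-\zeta_0)\,v_R[\mu].
\]
The function $\delta'=\delta+iA\psi^\flat$ satisfies, apart from the same source,
\[
i\partial_t\delta'=(-\Delta+\Phi)\delta'+i[\Delta,A]\psi^\flat+iA(\Phi'-\Phi)\psi^\flat+(W_1+W_2)\psi^\flat .
\]
The propagator of $-\Delta+\Phi$ is unitary. By \eqref{ap3}, $\|\psi^\flat\|_{H^1}\lesssim1$, and $\|W_1\|_\infty\lesssim|\bX-\bY|$. With \eqref{step2} we get
\begin{equation}\label{step3}
\|\delta_t\|\lesssim\kappa D(t)+\epsilon+\int_0^t\|W_2\psi^\flat\|\,\d t' .
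\end{equation}

The potential $W_2$ lives in $R_0/4\le|x|\le R$, where there is very little mass. Indeed, by \eqref{ap3},
\[
\big\||x|^2\1(|x|\ge R_0/4)\psi^\flat\big\|\le CR_0^{2-r}\lambda^{4r+1}\lesssim\lambda^{-r}.
\]
So $\nu'$ contributes $\lesssim\lambda^{-r}D(t)$ to the integral in \eqref{step3}. For $\nu$, apply Lemma \ref{response}(1) to $g=v_R(x,\cdot)$ with $R'=\min(5|x|,R)$. For $x$ in this region and $t'\le t$, it gives
\[
|x|^{-2}|v_R[\nu_{t'}](x)|\lesssim\sum_{i:\,t_i\le t}\frac{K^3|\su_i|}{(1+K|t'-t_i^*|)^2}.
\]
The time integral of the right side is $\lesssim\sum_iK^2|\su_i|\lesssim j_*\kappa D(t)\lesssim D(t)$, by \eqref{step1}. So $\nu$ also contributes $\lesssim\lambda^{-r}D(t)$.

\smallskip\noindent\textsc{Step 4: conclusion.} We have shown that
\[
D(t)\le\lambda^C\big((\lambda^{-L}+\lambda^{-r})D(t)+\epsilon\big),
\]
with $C$ independent of $L$ and $s$. For $L,r\ge C+1$ this yields $D(t)\lesssim\epsilon$. By \eqref{step1} and \eqref{Ginv}, $|G^{-1}\theta^{(j+1)}|\lesssim\epsilon$, which is below $N^{-0.47}$. This closes the induction.

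Finally, $\psi-\vp^\circ=\delta+\beta+(\vp-\vp^\circ)$. The last two terms are at most $N^{-1/5}$ by \eqref{small}. Together with \eqref{step2}, this proves the lemma.
\end{proof}

\subsection{End of the Proof}
Let $t\le T$ and choose $j$ with $t\in[t_j,t_{j+1})$. For good $\omega$, we combine \eqref{law}, \eqref{orbit}, \eqref{wrap} and Lemma \ref{shadow}. Since $\tilde\chi$ has the law of $\chi$, we obtain
\[
\Big|\E_\chi\int F\,\d Q_t^{\phi_j}-\E_\chi F\big(z_t^{R,\phi_{j_*}}\big)\Big|\le N^{-0.02+C/s}.
\]
Now average over $\omega$. The bad samples are negligible. By Lemma \ref{good}, for each fixed $\chi$ the laws of $\phi_j$ and $\phi_{j_*}$ are both within $N^{-1/50}$ of the law of $\vp_{\rm in}+\xi$. This proves Theorem \ref{key}.\qed

\section{The Distant Interaction: Proof of Proposition \ref{remove}}\label{S8}

Write $\Psi_{t'}=\Psi_{t'}^{\infty,\phi}$, and let $\mathcal U_R$ be the propagator with interaction $v_R$. The difference $H'$ of the two Hamiltonians is the quartic term with kernel $v'=v_\infty-v_R$. This kernel is supported in $|x|,|y|\ge R/2-C$.

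We may assume that $\mathsf A$ acts only on functions supported in $B_{R/10}^k$. Indeed, by \eqref{sub}, compressing $\mathsf A$ in this way changes both expectations by at most $Cm_k(\phi)(\fn/N)^{1/2}$. By Duhamel's formula, the difference to be estimated is
\begin{equation}\label{duh}
-2\int_0^t\Im\big\langle\mathcal U_R(t,t')H'\Psi_{t'},\,\widehat O\Psi'\big\rangle\,\d t',\qquad\Psi'=\mathcal U_R(t,t')\Psi_{t'} .
\end{equation}
We fix $t'$ and bound the integrand.

\smallskip\noindent\textsc{Step 1: exterior factors.} Call $a(g)$ or $a^*(g)$ an \emph{exterior factor} if $\|g\|\le1$ and $g$ is negligible on $B_{R/5}$. Up to negligible errors, such a factor changes $N_b$ and $N_{\rm ext}$ by one and commutes with $\widehat O$. For either interaction,
\[
[a(g),H_{\rm int}]=a(\uw g)+\frac1N\iint\overline{g(x)}\,v_\bullet(x,y)\,a_y^*a_ya_x\,\d x\,\d y ,\qquad v_\bullet\in\{v_R,v_\infty\}.
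\]
The first term is negligible on $|\bX|\le R_0/4$. The second involves only bosons outside $B_{R/10}$. So on the subspace \eqref{sub}, also after finitely many such operators have been applied, we have the norm bounds
\begin{equation}\label{rules}
\|a^\#(g)\|\le C\fn^{1/2},\qquad\|[a^\#(g),H_{\rm int}]\|\le CN^{-1}\fn^{3/2},
\end{equation}
where $a^\#$ is $a$ or $a^*$. By Lemma \ref{apriori}, all the states below lie in that subspace up to negligible vectors.

\smallskip\noindent\textsc{Step 2: expansion in wave packets.} For $\mathsf z=(y,q)\in\R^6$ let $\gamma_{\mathsf z}(x)=\pi^{-3/4}e^{iq\cdot x-|x-y|^2/2}$. These functions resolve the identity, so
\[
H'=\frac1{2N}\int\mathsf v(\mathsf z_1,\dots,\mathsf z_4)\,a^*(\gamma_{\mathsf z_1})a^*(\gamma_{\mathsf z_2})a(\gamma_{\mathsf z_4})a(\gamma_{\mathsf z_3})\,\d\mathsf z_1\cdots\d\mathsf z_4,
\]
with $\mathsf v=(2\pi)^{-12}\langle\gamma_{\mathsf z_1}\otimes\gamma_{\mathsf z_2},v'\,\gamma_{\mathsf z_3}\otimes\gamma_{\mathsf z_4}\rangle$. Since $v'$ has bounded derivatives, $\mathsf v$ is bounded and decays rapidly in $\mathsf z_1-\mathsf z_3$ and $\mathsf z_2-\mathsf z_4$. It carries an additional negligible factor if some $|y_i|<R/3$. Also, $\|\Pi\gamma_{\mathsf z}\|\le e^{-c|\mathsf z|^2}$ for $|\mathsf z|\ge\Lambda$.

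Hence, when $H'$ acts on $\widehat\Pi\Psi_{t'}$, we may restrict the integral, with negligible error, to the set
\[
|\mathsf z_i|\le2\Lambda,\qquad|y_i|\ge R/3,\qquad|\mathsf z_1-\mathsf z_3|\le\lambda,\qquad|\mathsf z_2-\mathsf z_4|\le\lambda .
\]
This set has volume at most $N^{C/s}$. Passing from $\Psi_{t'}$ to $\widehat\Pi\Psi_{t'}$ and back costs at most $N^{-3}$, by Lemma \ref{apriori}.

Call the two factors with indices $1$ and $3$ \emph{outgoing} if $(y_1+y_3)\cdot(q_1+q_3)\ge0$, and \emph{incoming} otherwise. Do the same for the indices $2$ and $4$. The Gaussian $e^{i\vartheta\Delta}\gamma_{\mathsf z}$ has centre $y+2\vartheta q$ and width $O(T)$ for $|\vartheta|\le T$. So an outgoing factor remains exterior under the free evolution for $0\le\vartheta\le T$, and an incoming factor does so for $-T\le\vartheta\le0$.

\smallskip\noindent\textsc{Step 3: incoming factors are numbers.} Let $a(\gamma_{\mathsf z})$ be incoming, and put $c_{\mathsf z}=\sqrt N\langle\gamma_{\mathsf z},e^{it'\Delta}\phi\rangle$. The initial state is an eigenvector of $a(e^{-it'\Delta}\gamma_{\mathsf z})$ with eigenvalue $c_{\mathsf z}$. Duhamel's formula and \eqref{rules} give
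\[
\|(a(\gamma_{\mathsf z})-c_{\mathsf z})\Psi_{t'}\|\le CTN^{-1}\fn^{3/2}\le1 .
\]
It follows that $\|(a^*(\gamma_{\mathsf z})-\overline{c_{\mathsf z}})\Psi_{t'}\|\le2$ and $|c_{\mathsf z}|\le C\fn^{1/2}$.

In each monomial, we move the incoming factors to the right one at a time and replace them by these numbers. The commutators are bounded, so by \eqref{rules} the error is $O(\fn^{3/2})$ per monomial. We conclude that
\[
\|H'\Psi_{t'}-\mathcal O\Psi_{t'}\|\le N^{-1+C/s}\fn^{3/2}\le N^{-1/10+C/s},
\]
where $\mathcal O$ is a polynomial in outgoing factors only. It is symmetric, because the construction is invariant under $(\mathsf z_1,\mathsf z_2)\leftrightarrow(\mathsf z_3,\mathsf z_4)$.

\smallskip\noindent\textsc{Step 4: outgoing factors do not matter.} Let $\mathcal O'$ be obtained from $\mathcal O$ by evolving all its wave packets freely for the time $t-t'$. They stay exterior on the way. By \eqref{rules}, the commutator of a monomial with $H_{\rm int}$ has norm $O(N^{-1}\fn^3)$, where we count the numbers $c_{\mathsf z}$ as part of the monomial. Duhamel's formula gives
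\[
\|\mathcal U_R(t,t')\mathcal O\Psi_{t'}-\mathcal O'\Psi'\|\le N^{-2+C/s}\fn^3\le N^{-1/5+C/s}.
\]
The operators $\mathcal O'$ and $\widehat O$ are symmetric and commute up to a negligible error. So $\Im\langle\mathcal O'\Psi',\widehat O\Psi'\rangle$ is negligible. Since $\|\widehat O\Psi'\|\le Cm_k(\phi)$, the integrand in \eqref{duh} is at most $Cm_k(\phi)N^{-1/10+C/s}$. Integration over $t'\le T$ proves Proposition \ref{remove}.\qed

\end{document}
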